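\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\counterwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathsf{E}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\fh}{\widehat{f}}
\newcommand{\At}{\widetilde{A}}

\begin{document}

\title{\textbf{A power saving for sets with no three collinear points\\ over finite fields of fixed characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m_2(d,q)$ be the largest size of a cap, a set with no three collinear points, in the projective space $\PG(d,q)$. The classical bound $m_2(d,q)=O(q^{d-1})$ is tight for $d\le 3$, and Ihringer and Verstra\"ete conjectured that its exponent can be lowered in higher dimensions. We prove this for all $d\ge 6$ in every fixed characteristic $p$: we have $m_2(d,q)\le q^{d-1-\varepsilon(p)}$ for all large powers $q$ of $p$. The Ellenberg--Gijswijt theorem gives such a bound only when $d$ exceeds a threshold that grows with $p$.

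The main step is a structure theorem valid over all finite fields. For $d\ge 6$, the cone over a cap of size $q^{d-1-o(1)}$ contains a set of $q^{d-1-o(1)}$ vectors with doubling constant $q^{o(1)}$.

The proof shows that the large Fourier spectrum of such a cap is additively non-smoothing, and then carries the structure of the spectrum back to the cap.
\end{abstract}

\section{Introduction}

Let $\PG(d,q)$ be the $d$-dimensional projective space over $\F_q$. A \textit{cap} is a set of points in $\PG(d,q)$ no three of which are collinear, and $m_2(d,q)$ is the largest size of a cap. Determining $m_2(d,q)$ is the \textit{packing problem}, which goes back to Bose~\cite{Bose} and Segre~\cite{Segre}. It is equivalent to finding the longest linear code over $\F_q$ with redundancy $d+1$ and minimum distance at least $4$. Every line through a fixed point of a cap contains at most one further point of it, so
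\begin{equation}\label{eq:trivial}
m_2(d,q)\le 1+\frac{q^d-1}{q-1}\le 2q^{d-1}.
\end{equation}
Conics and elliptic quadrics show that this order of magnitude is correct for $d=2$ and $d=3$.

A point set is \textit{$(k,c)$-evasive} if no $k$-flat contains more than $c$ of its points. Chen, Liu, Nie and Zeng~\cite{CLNZ} proved counting and random Tur\'an results for $(d-1,d)$-evasive sets, whose maximum size is $(1+o(1))q$. They proposed extending these results to other evasive sets, for many of which even the maximum size is unknown. Caps are the $(1,2)$-evasive sets, and for $d\ge4$ they are the first such case. This paper lowers the exponent in~\eqref{eq:trivial}. The two subsections below state the bound and the structure theorem behind it.

\subsection{Extremal and counting results}

For fixed $d\ge 4$ and large $q$, the best constructions have order $q^{\lfloor 2d/3\rfloor}$ and go back to Segre~\cite{Segre}. The bound~\eqref{eq:trivial} has been refined many times by geometric methods, for instance by Nagy--Sz\H{o}nyi~\cite{NS}, Storme--Thas--Vereecke~\cite{STV} and Thas~\cite{Thas}; see the survey~\cite{HT}. All of these bounds have order $q^{d-1}$. Ihringer and Verstra\"ete~\cite{IV} conjectured a bound of the form $O(q^{d-1-\varepsilon})$.

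The closest earlier result comes from the polynomial method of Croot--Lev--Pach~\cite{CLP} and Ellenberg--Gijswijt~\cite{EG}. When $q$ is a power of $p$, applying it over $\F_p$ gives $m_2(d,q)=O(q^{\gamma_p d})$. Here $\gamma_2=0.918\ldots$, $\gamma_3=0.922\ldots$, and $1-\gamma_p=\Theta(1/\log p)$. This improves on~\eqref{eq:trivial} when $d>1/(1-\gamma_p)$, a threshold that exceeds $12$ already for $p=2,3$ and tends to infinity with $p$. We show that dimension six suffices in every characteristic.

\begin{theorem}\label{thm:main}
For every prime $p$ there exist $\varepsilon>0$ and $q_0$ such that, for every $d\ge 6$ and every power $q\ge q_0$ of $p$,
\[
m_2(d,q)\le q^{d-1-\varepsilon}.
\]
\end{theorem}

Equivalently, for these $q$, a linear code with minimum distance at least $4$ and redundancy $r\ge 7$ has length at most $q^{r-2-\varepsilon}$. Theorem~\ref{thm:main} does not settle the whole conjecture. It leaves open the dimensions $4$ and $5$, and the case of growing characteristic (see Section~\ref{sec:remarks}).

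Lim, Nie and Zeng~\cite{LNZ} proved that $\F_q^d$ contains at most $2^{O(q^{d-k})}$ sets that are $(k,c)$-evasive, which is tight when $c$ is large. For caps, Theorem~\ref{thm:main} gives a smaller power of $q$ in the exponent.

\begin{corollary}\label{cor:count}
For every prime $p$ there exists $\varepsilon>0$ such that, for every fixed $d\ge 6$ and every sufficiently large power $q$ of $p$, there are at most $2^{q^{d-1-\varepsilon}}$ caps in $\PG(d,q)$.
\end{corollary}

\subsection{Structural results}

The \textit{cone} $\At$ over a set $A\subset\PG(d,q)$ consists of all nonzero vectors in $\F_q^{d+1}$ that represent points of $A$. The following theorem makes no assumption on the characteristic.

\begin{theorem}\label{thm:structure}
For every $d\ge 6$ and $\delta>0$ there exists $\varepsilon>0$ such that the following holds for all sufficiently large prime powers $q$. If $A\subset \PG(d,q)$ is a cap with $|A|\ge q^{d-1-\varepsilon}$, then there is a set $S\subset\At$ with
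\[
|S|\ge q^{d-1-\delta}\qquad\text{and}\qquad |S+S|\le q^{\delta}|S|.
\]
\end{theorem}

Here is an outline of the proof. A cap with about $q^{d-1}$ points has a set $\Delta$ of about $q^3$ large negative Fourier coefficients. Since the secants through an outside point are disjoint on the cap, every nontrivial exponential sum over $\Delta$ is at most about $q^2$. This makes $\Delta$ \textit{additively non-smoothing}, a notion introduced by Bateman and Katz~\cite{BK} for cap sets in $\F_3^n$ and developed by Bloom and Sisask~\cite{BS}. Such sets contain pieces that are nearly invariant under an approximate group.

The idea of finding these pieces at an extreme scale of popular differences is due to Bateman and Katz. We need a piece whose exponential sum is also concentrated on $\At$, so we prove the required version in full. We then use the approximate group to localize this sum until the uncertainty principle is nearly an equality, which produces $S$.

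\bigskip

Section~\ref{sec:prelim} lists the tools we quote. Theorem~\ref{thm:structure} is proved in Section~\ref{sec:structure}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:count} are deduced in Section~\ref{sec:fixed}. Section~\ref{sec:remarks} discusses what remains open.

We argue along sequences of caps with $q\to\infty$. Every object may vary along the sequence unless it is called a constant. We write $x\lesssim y$ if $x\le q^{o(1)}y$, and $x\approx y$ if $x\lesssim y\lesssim x$. When such a bound is asserted for all elements of a set, the $o(1)$ term is uniform over that set. Pairs and triples are ordered and may have repeated entries.

\section{Preliminaries}\label{sec:prelim}

Let $V=\F_q^{d+1}$ and fix a nontrivial additive character $\chi$ of $\F_q$. For $f\colon V\to\mathbb{C}$ and $B\subset V$, put
\[
\fh(a)=\E_{x\in V}\,f(x)\chi(-a\cdot x),\qquad \|f\|_r=(\E|f|^r)^{1/r},\qquad g_B(x)=\sum_{a\in B}\chi(a\cdot x).
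\]
Parseval's identity gives $\|f\|_2^2=\sum_a|\fh(a)|^2$ and $\|g_B\|_2^2=|B|$. The \textit{additive energy} $\En(B,B')$ is the number of solutions of $a+a'=b+b'$ with $a,b\in B$ and $a',b'\in B'$. It equals $\E|g_Bg_{B'}|^2$. We write $\En(B)=\En(B,B)$.

A \textit{$K$-approximate group} is a set $H=-H$ containing $0$ such that $H+H$ is covered by $K$ translates of $H$. Its $k$-fold sumset satisfies $|kH|\le K^{k-1}|H|$. We use two forms of the Balog--Szemer\'edi--Gowers theorem, both for finite nonempty subsets of an abelian group.

\begin{lemma}[see {\cite[Section 2.5]{TV}}]\label{lem:bsg}
There is an absolute constant $C$ such that the following holds for $K\ge2$. If $\En(S)\ge |S|^3/K$, then some $S'\subset S$ satisfies $|S'|\ge K^{-C}|S|$ and $|S'+S'|\le K^C|S'|$.
\end{lemma}

\begin{lemma}[Tao--Vu {\cite[Theorem 2.35]{TV}}]\label{lem:asym}
For every $\varepsilon>0$ there is $C$ such that the following holds for $K\ge 2$ and $L\ge 10$, with $M=K^CL^{\varepsilon}$. If $\En(Y,P)\ge |Y||P|^2/K$ and $|Y|\le L|P|$, then there are an $M$-approximate group $H$ and a set $R$ such that
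\[
|H|\ge |P|/M,\qquad |R||H|\le M|Y|,\qquad |Y\cap(R+H)|\ge |Y|/M.
\]
\end{lemma}

The last two tools are needed only in Section~\ref{sec:fixed}.

\begin{lemma}[Gowers--Green--Manners--Tao~\cite{GGMT}]\label{lem:pfr}
For every prime $p$ there is $C$ such that the following holds. If $S\subset\F_p^n$ is nonempty and $|S+S|\le K|S|$, then $S$ is covered by at most $(2K)^C$ cosets of a subgroup of size at most $|S|$.
\end{lemma}

\begin{lemma}[Tao's slice rank lemma, see~\cite{BCC}]\label{lem:slice}
Let $S$ be a finite set, and let $T\colon S^3\to\F_p$ be nonzero exactly on the diagonal. Suppose $T$ is a sum of $r$ terms, each the product of a function of one of the three variables and a function of the other two. Then $|S|\le r$.
\end{lemma}

\section{Structural results for caps in \texorpdfstring{$\PG(d,q)$}{PG(d,q)}}\label{sec:structure}

This section contains the proof of Theorem~\ref{thm:structure}. Fix $d\ge 6$ and a sequence of caps $A\subset\PG(d,q)$ with $|A|\approx q^{d-1}$. Let $f$ be the indicator function of $\At$, and let $\alpha=\E f\approx 1/q$. Note that $|V|\ge q^7$.

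\subsection{The large spectrum of a cap}

The function $\fh$ is real and invariant under multiplication by $\F_q^*$. Define
\[
\Delta=\{a\in V:\ \fh(a)\le-\alpha^2/2\}\qquad\text{and}\qquad g=g_\Delta .
\]
Thus $\Delta$ is also invariant under $\F_q^*$. For $B\subset V$, we measure the concentration of $g_B$ on the cone by
\[
Q(B)=\E\, f|g_B|^2=\sum_{a,b\in B}\fh(a-b).
\]

\begin{lemma}\label{lem:spectrum}
The following statements hold.
\begin{enumerate}[(i)]
\item $|\fh(a)|\le 2/q^2$ for all $a\ne0$.
\item $|\Delta|\approx q^3$.
\item $|g(x)|\lesssim q^2$ for all $x\neq 0$.
\item $Q(B)\gtrsim |B|^2/q^3$ for all $B\subset\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a\neq0$ we have $\fh(a)=(q|A\cap a^\perp|-|A|)/|V|$. Applying~\eqref{eq:trivial} to $A$ and to $A\cap a^\perp$ gives (i).

We next count the solutions of $y+z=x$ with $y,z\in\At$. If $x\in\At$, then $y$ and $z$ must be multiples of $x$, so there are $q-2$ solutions. If $x\notin\At\cup\{0\}$, then $y$ and $z$ are linearly independent. The point $[y]$ determines $[z]$ as the other point of $A$ on the line through $[x]$ and $[y]$, and these two points determine $y$ and $z$. So there are at most $|A|$ solutions. Dividing by $|V|$, we get
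\begin{equation}\label{eq:secants}
\sum_a\fh(a)^3=\frac{\alpha(q-2)}{|V|}=o(\alpha^3),\qquad
\sum_a\fh(a)^2\chi(a\cdot x)\le \frac{2}{q^2}\quad\text{for }x\ne0.
\end{equation}

In the first sum, $a=0$ contributes $\alpha^3$. The other terms outside $\Delta$ contribute at least $-(\alpha^2/2)\sum_a\fh(a)^2=-\alpha^3/2$. Hence $\sum_{a\in\Delta}|\fh(a)|^3\gtrsim q^{-3}$, and (i) gives $|\Delta|\gtrsim q^3$. Parseval's identity gives $|\Delta|\le 4/\alpha^3$, which completes (ii).

For $x\neq0$, averaging the second sum in~\eqref{eq:secants} over all multiples of $x$ shows that
\[
\sum_{a\in x^\perp}\fh(a)^2\le \frac{\alpha}{q}+\frac{2}{q^2}.
\]
So $|\Delta\cap x^\perp|\lesssim q^2$. By invariance, $g(x)=(q|\Delta\cap x^\perp|-|\Delta|)/(q-1)$, and (iii) follows.

Finally, $|\E fg_B|\ge\alpha^2|B|/2$ for $B\subset\Delta$. The Cauchy--Schwarz inequality then gives $Q(B)\ge\alpha^3|B|^2/4$, which is (iv).
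\end{proof}

\subsection{Popular differences}

Let $\rho(z)$ be the number of pairs $(a,b)\in\Delta^2$ with $a-b=z$, so that $\sum_z\rho(z)\chi(z\cdot x)=|g(x)|^2$. Separating the point $x=0$ and using Lemma~\ref{lem:spectrum}, we obtain
\begin{align}
\sum_z\rho(z)^2&=\E|g|^4\lesssim \frac{q^{12}}{|V|}+q^4|\Delta|\lesssim q^7,\label{eq:four}\\
\sum_{z,z'}\rho(z)\rho(z')\rho(z+z')&=\E|g|^6\lesssim \frac{q^{18}}{|V|}+q^8|\Delta|\lesssim q^{11}.\label{eq:six}
\end{align}

The \textit{shape} of a triple $(a,b,c)$ is $(a-b,b-c)$. Two triples have the same shape exactly when they are translates. A triple in $\Delta^3$ is \textit{$t$-popular} if $\rho(a-b)$, $\rho(b-c)$ and $\rho(a-c)$ are all at least $t$. By~\eqref{eq:six},
\begin{equation}\label{eq:shapes}
\text{the $t$-popular triples have $\lesssim q^{11}/t^3$ different shapes.}
\end{equation}

The \textit{weight} of a set $\mathcal{P}\subset\Delta^2$ is $W(\mathcal{P})=\sum_{(a,b)\in\mathcal{P}}\rho(a-b)$. By~\eqref{eq:four} we have $W(\Delta^2)\lesssim q^7$. For any function $\varphi$ on $V$, the Cauchy--Schwarz inequality gives
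\begin{equation}\label{eq:cs}
\sum_{(a,b)\in\mathcal{P}}|\varphi(a-b)|\le W(\mathcal{P})^{1/2}\Big(\sum_{a,b\in\Delta}\frac{|\varphi(a-b)|^2}{\rho(a-b)}\Big)^{1/2}\le W(\mathcal{P})^{1/2}\Big(\sum_z|\varphi(z)|^2\Big)^{1/2}.
\end{equation}

For the rest of this subsection we assume that there is a constant $\eta\in(0,1)$ with
\begin{equation}\label{eq:assume}
\rho(w)\le q^{3-\eta}\quad\text{for all }w\neq0.
\end{equation}
The next lemma picks out the lowest popularity $m$ that still carries full weight.

\begin{lemma}\label{lem:core}
After passing to a subsequence, there are a set $\Lambda\subset\Delta$, a constant $\beta>1$, and $m\approx q^\beta$ with the following properties.
\begin{enumerate}[(a)]
\item $\sum_{b\in\Lambda}\fh(a-b)\gtrsim 1$ for all $a\in\Lambda$.
\item The pairs $(a,b)\in\Lambda^2$ with $\rho(a-b)\le m$ have weight $\gtrsim q^7$.
\item For every $\delta\gtrsim1$ there is $L\lesssim1$ such that the pairs $(a,b)\in\Lambda^2$ with $\rho(a-b)<m/L$ have weight at most $\delta q^7$.
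\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=q^{1-\eta/6}$, and call $a,b\in\Delta$ adjacent if $\rho(a-b)\ge t$. By~\eqref{eq:four} and~\eqref{eq:assume}, the number of pairs of triples in $\Delta^3$ with the same shape is
\[
\sum_w\rho(w)^3\le|\Delta|^3+q^{3-\eta}\sum_w\rho(w)^2\lesssim q^{10-\eta}.
\]
By~\eqref{eq:shapes} and Cauchy--Schwarz, there are $\lesssim (q^{8+\eta/2}q^{10-\eta})^{1/2}=q^{9-\eta/4}$ triples that are $t$-popular.

Suppose there are $\gtrsim q^6$ adjacent pairs along some subsequence. Then $\gtrsim q^3$ elements have $\gtrsim q^3$ neighbours each, and the neighbourhood $\Lambda_0$ of one of them contains $\lesssim q^{6-\eta/4}$ adjacent pairs. If there is no such subsequence, let $\Lambda_0=\Delta$. In both cases $|\Lambda_0|\approx q^3$, and for some constant $\gamma\in(0,\eta/6)$ and all large $q$, the set $\Lambda_0$ contains at most $q^{6-2\gamma}$ adjacent pairs. Therefore
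\begin{equation}\label{eq:gap}
W\big(\{(a,b)\in\Lambda_0^2:\ \rho(a-b)\le q^{1+\gamma}\}\big)\lesssim q^6t+q^{6-2\gamma}q^{1+\gamma}\lesssim q^{7-\gamma}.
\end{equation}

Let $\kappa=Q(\Lambda_0)/(2|\Lambda_0|)$. By Lemma~\ref{lem:spectrum}(iv), $\kappa\gtrsim1$. Choose $\Lambda\subset\Lambda_0$ to maximize $Q(\Lambda)-\kappa|\Lambda|$. For $a\in\Lambda$, maximality gives
\[
\kappa\le Q(\Lambda)-Q(\Lambda\setminus\{a\})=2\sum_{b\in\Lambda}\fh(a-b)-\alpha,
\]
which proves (a). It also gives $Q(\Lambda)\ge Q(\Lambda_0)/2\gtrsim q^3$. By~\eqref{eq:cs} we have $Q(\Lambda)\le (\alpha W(\Lambda^2))^{1/2}$, so $W(\Lambda^2)\approx q^7$.

For a constant $\theta$, define
\[
e(\theta)=\limsup_{q\to\infty}\ \log_q W\big(\{(a,b)\in\Lambda^2:\ \rho(a-b)\le q^\theta\}\big).
\]
This function is nondecreasing and at most $7$, and $e(4)=7$. Let $\beta=\inf\{\theta: e(\theta)=7\}$. By~\eqref{eq:gap}, $\beta\ge1+\gamma$. For each $k$, choose a later term of the sequence in which the pairs in $\Lambda^2$ with $\rho(a-b)\le q^{\beta+1/k}$ have weight at least $q^{7-1/k}$, and set $m=q^{\beta+1/k}$ for that term. Then (b) holds along this subsequence.

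For (c), take the least positive integer $L$ that works. Every constant $\theta<\beta$ has $e(\theta)<7$, so $L\le\lceil m/q^\theta\rceil$ for large $q$. Hence $L\lesssim1$.
\end{proof}

Put $s=q^4/m$, so that $s\approx q^{4-\beta}$ is smaller than $q^3$ by a fixed power of $q$. By (b) and (c), there is a symmetric set $\Gamma\subset\Lambda^2$ with
\begin{equation}\label{eq:graph}
|\Gamma|\approx q^7/m=q^3s\qquad\text{and}\qquad \rho(a-b)\approx m\ \text{ for all }(a,b)\in\Gamma.
\end{equation}
Write $\Gamma(a)=\{b:(a,b)\in\Gamma\}$. By~\eqref{eq:six},
\[
\sum_a|\Gamma(a)|^2\lesssim\frac1{m^2}\sum_{a\in V}\Big(\sum_{b\in\Delta}\rho(a-b)\Big)^2=\frac{\E|g|^6}{m^2}\lesssim q^3s^2.
\]
So for a suitable $K\lesssim1$, at most half of the pairs in $\Gamma$ contain an element $a$ with $|\Gamma(a)|>Ks$. We delete these pairs. Then~\eqref{eq:graph} still holds, and
\begin{equation}\label{eq:degree}
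|\Gamma(a)|\lesssim s\quad\text{for all }a.
\end{equation}

For $a\in\Lambda$, let $N_L(a)=\{c\in\Lambda:\ \rho(a-c)\ge m/L\}$. Whenever $L\lesssim1$, we have
\begin{equation}\label{eq:balls}
\sum_{a\in\Lambda}|N_L(a)|\le L\,W(\Delta^2)/m\lesssim q^3s.
\end{equation}
Thus $N_L(a)$ is on average hardly larger than $\Gamma(a)$. The next lemma shows that one more step from $\Gamma(a)$ nevertheless rarely leaves $N_L(a)$.

\begin{lemma}\label{lem:closure}
Let $\varphi$ be $\rho/q^4$ or $|\fh|$. For every $\delta\gtrsim1$ there is $L\lesssim1$ such that, for large $q$,
\[
\sum_{(a,b)\in\Gamma}\ \sum_{c\in\Lambda\setminus N_L(a)}\varphi(b-c)\le\delta q^3s.
\]
\end{lemma}
\begin{proof}
First let $\varphi=\rho/q^4$. Put $Z=\{a-b:(a,b)\in\Gamma\}$. By~\eqref{eq:four} and~\eqref{eq:graph}, we have $|Z|\lesssim q^7/m^2=s^2/q$. Let $\mathcal{P}_L$ be the set of $(a,c)\in\Lambda^2$ with $c\notin N_L(a)$. The sum in the lemma is at most $q^{-4}\sum_{(a,c)\in\mathcal{P}_L}\psi(a-c)$, where
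\[
\psi(z)=\sum_{z'\in Z}\rho(z-z')=\E_x\, g_Z(x)|g(x)|^2\chi(-z\cdot x).
\]
The point $x=0$ contributes $|Z||\Delta|^2/|V|\lesssim s^2/q^2$ to $\psi(z)$. By Lemma~\ref{lem:spectrum}(iii) and Parseval's identity, the remainder $\psi_0$ satisfies $\sum_z|\psi_0(z)|^2\lesssim q^8|Z|\lesssim q^7s^2$. Using $|\mathcal{P}_L|\lesssim q^6$ and~\eqref{eq:cs}, we find that the sum in the lemma is
\[
\lesssim s^2+q^3s\big(W(\mathcal{P}_L)/q^7\big)^{1/2},
\]
uniformly in $L$. The first term is smaller than $q^3s$ by a fixed power of $q$. Lemma~\ref{lem:core}(c) makes the second term as small as required.

Now let $\varphi=|\fh|$. For $K\ge1$ we have $\varphi\le K\rho/q^4+\varphi'$, where $\varphi'$ is the restriction of $\varphi$ to the set on which $\varphi>K\rho/q^4$. Moreover,
\[
\sum_{b,c\in\Delta}\varphi'(b-c)=\sum_z\rho(z)\varphi'(z)\le\frac{q^4}{K}\sum_z\fh(z)^2\lesssim\frac{q^3}{K}.
\]
By~\eqref{eq:degree}, we can choose $K\lesssim1$ so that $\varphi'$ contributes at most $\delta q^3s/2$. It remains to apply the first case with $\delta/(2K)$ in place of $\delta$.
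\end{proof}

\subsection{Finding a cluster}

A \textit{cluster} consists of a nonempty set $X\subset\Delta$ and a $q^{o(1)}$-approximate group $H\subset V$ such that
\begin{enumerate}[(C1)]
\item $|H|\gtrsim q$,
\item $|\Delta\cap(a+2H)|\gtrsim|H|$ for all $a\in X$, and
\item $Q(X)\gtrsim|X|$.
\end{enumerate}

\begin{proposition}\label{prop:cluster}
Along some subsequence there is a cluster.
\end{proposition}
\begin{proof}
Suppose first that, along a subsequence, $\rho(w)\gtrsim q^3$ for some $w\neq0$. Let $H=\F_qw$. Since $\rho$ is invariant under $\F_q^*$,
\[
\sum_{a\in\Delta}|\Delta\cap(a+H)|=\sum_{z\in H}\rho(z)\gtrsim q^4.
\]
So there is a set $X\subset\Delta$ of size $\approx q^3$ that satisfies (C2). It satisfies (C3) by Lemma~\ref{lem:spectrum}(iv).

Otherwise~\eqref{eq:assume} holds for some constant $\eta$ and all large $q$, and we use the objects constructed in the previous subsection.

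\medskip\noindent\textit{Step 1: translations that preserve many edges at a vertex.}
For $b\in\Lambda$ and $w\in V$, let
\[
r(b,w)=|\{a\in\Gamma(b):\ (a+w,b+w)\in\Gamma\}|.
\]
By~\eqref{eq:graph} and~\eqref{eq:degree},
\begin{equation}\label{eq:r}
r(b,w)\lesssim s\qquad\text{and}\qquad\sum_w r(b,w)\le\sum_{a\in\Gamma(b)}\rho(a-b)\lesssim sm=q^4.
\end{equation}

There are at least $|\Gamma|^2/|\Lambda|\gtrsim q^3s^2$ triples $(a,b,c)$ with $a,c\in\Gamma(b)$. Each has $\rho(b-c)/q^4\gtrsim1/s$. So by Lemma~\ref{lem:closure}, for a suitable $L\lesssim1$, at least half of them satisfy $c\in N_L(a)$. These triples are $t$-popular for some $t\approx m$, and by~\eqref{eq:shapes} they have $\lesssim q^{11}/m^3=s^3/q$ shapes. Counting pairs of them with the same shape, we obtain
\[
\sum_{b,w}r(b,w)^2\gtrsim\frac{(q^3s^2)^2}{s^3/q}=q^7s.
\]

On the other hand, $\sum_{b,w}r(b,w)\lesssim q^7$ by~\eqref{eq:r}. So for a suitable $\kappa\gtrsim1$, at least half of the last sum comes from terms with $r(b,w)\ge\kappa s$. Put $P(b)=\{w: r(b,w)\ge\kappa s\}$. Using~\eqref{eq:r} again, we get
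\begin{equation}\label{eq:P}
|P(b)|\lesssim m\quad\text{for all }b,\qquad\text{and}\qquad\sum_b\sum_{w\in P(b)}r(b,w)\gtrsim q^7.
\end{equation}

\medskip\noindent\textit{Step 2: approximate groups.}
The double sum in~\eqref{eq:P} counts certain triples $(b,a,w)$, all of which satisfy $a\in\Gamma(b)$, $w\in P(b)$ and $a+w\in\Lambda$. Each has $\rho(w)\ge r(b,w)\gtrsim s$, that is, $\rho(w)/q^4\gtrsim1/m$. Apply Lemma~\ref{lem:closure} to the paths $b,a,a+w$. It shows that $\lesssim\delta q^3sm=\delta q^7$ of the triples have $a+w\notin N_L(b)$. Hence, for a suitable $L\lesssim1$, there are $\gtrsim q^7$ triples with $a+w\in N_L(b)$.

Each $b$ occurs in at most $|\Gamma(b)||P(b)|\lesssim sm=q^4$ of these triples. Together with~\eqref{eq:balls}, this gives a set $\Lambda'\subset\Lambda$ of size $\approx q^3$ such that every $b\in\Lambda'$ occurs in $\gtrsim sm$ of them and has $|N_L(b)|\lesssim s$. For such $b$ we must have $|\Gamma(b)|\approx s$ and $|P(b)|\approx m$. By Cauchy--Schwarz,
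\[
\En(\Gamma(b),P(b))\gtrsim\frac{(sm)^2}{|N_L(b)|}\gtrsim|\Gamma(b)||P(b)|^2.
\]

Apply Lemma~\ref{lem:asym}, using $|\Gamma(b)|\le q^4|P(b)|$ and letting $\varepsilon$ tend to zero sufficiently slowly. For each $b\in\Lambda'$ we obtain a $q^{o(1)}$-approximate group $H_b$ and a set $R_b$ with
\[
|H_b|\gtrsim m,\qquad|R_b||H_b|\lesssim s,\qquad|\Gamma(b)\cap(R_b+H_b)|\gtrsim s.
\]
Among the sets $\Gamma(b)\cap(z+H_b)$ with $z\in R_b$, keep those of size at least $|\Gamma(b)\cap(R_b+H_b)|/(2|R_b|)\gtrsim|H_b|$. Let $X_b$ be their union. Then $|X_b|\approx s$. Since $z+H_b\subset a+2H_b$ whenever $a\in z+H_b$, the pair $(X_b,H_b)$ satisfies (C1) and (C2).

\medskip\noindent\textit{Step 3: concentration on the cone.}
By Lemma~\ref{lem:core}(a), every $b\in\Lambda'$ satisfies
\[
\sum_{a\in X_b}\sum_{c\in\Lambda}\fh(a-c)\gtrsim s.
\]
Recall that $X_b\subset\Gamma(b)$ and $|\Lambda'|\approx q^3$. Lemma~\ref{lem:closure} with $\varphi=|\fh|$ therefore gives $L'\lesssim1$ such that, for at least half of the $b\in\Lambda'$, the terms with $c\notin N_{L'}(b)$ make up at most half of this sum. By~\eqref{eq:balls}, we can choose such a $b$ for which $N=N_{L'}(b)$ has size $\lesssim s$. Then
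\[
s\lesssim\sum_{a\in X_b}\sum_{c\in N}\fh(a-c)=\E\, f\,\overline{g_{X_b}}\,g_N\le Q(X_b)^{1/2}|N|^{1/2}.
\]
So $Q(X_b)\gtrsim s\approx|X_b|$, which is (C3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

We first turn a cluster into a subset of the cone with nearly maximal energy.

\begin{proposition}\label{prop:energy}
If there is a cluster, then some $S\subset\At$ has $|S|\approx q^{d-1}$ and $\En(S)\gtrsim|S|^3$.
\end{proposition}
\begin{proof}
Let $(X,H)$ be a cluster, and let $\mu$ be the uniform probability measure on $3H$. We write $*$ for convolution with respect to counting measure. By (C2), every $a\in X+H$ has $|\Delta\cap(a+3H)|\gtrsim|3H|$. Thus $1_{X+H}\lesssim1_\Delta*\mu$ pointwise, and in particular $|X+H|\lesssim q^3$. For every $B\subset X+H$, Young's inequality and Lemma~\ref{lem:spectrum} now give
\begin{equation}\label{eq:energyB}
\En(B)\lesssim\sum_z(1_B*1_\Delta*\mu)(z)^2\le\E|g_Bg|^2\lesssim\frac{|B|^2q^6}{|V|}+q^4|B|\lesssim q^4|B|.
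\end{equation}

Next we localize $g_X$ using $g_H$. We have $|g_H|\le|H|$, $\E|g_H|^2=|H|$, and $\E|g_H|^4\ge|H|^4/|2H|\gtrsim|H|^3$. Let
\[
T=\{x:\ |g_H(x)|^2\ge\E|g_H|^4/(2|H|)\}.
\]
This set carries at least half of the fourth moment. Hence
\[
|g_H|\gtrsim|H|\ \text{ on }T\qquad\text{and}\qquad\E\,1_T|g_H|^2\gtrsim|H|.
\]
For $y\in V$, put $S_y=\At\cap(T+y)$. By Lemma~\ref{lem:spectrum}(i) and (C1),
\begin{equation}\label{eq:small}
\frac{|S_y|}{|V|}\lesssim\frac{\E_xf(x)|g_H(x-y)|^2}{|H|^2}\le\frac1{|H|^2}\sum_{h,h'\in H}|\fh(h-h')|\le\frac{\alpha}{|H|}+\frac2{q^2}\lesssim\frac1{q^2}.
\end{equation}
Put $u_y(x)=g_X(x)g_H(x-y)$. Averaging over $y$ and using (C3), we have
\[
\E_y\|u_y\|_2^2=|X||H|\qquad\text{and}\qquad\E_y\|u_y1_{S_y}\|_2^2=Q(X)\cdot\E\,1_T|g_H|^2\gtrsim|X||H|.
\]
So for some $y$, the function $u_y$ is nonzero, and $u=u_y/\|u_y\|_2$ and $S=S_y$ satisfy $\|u1_S\|_2\gtrsim1$. The Fourier transform of $u$ is supported on $X+H$.

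The Fourier coefficients of $u$ of modulus at most $1/|V|$ contribute at most $|V|^{-1/2}$ in $L^2$ norm. The others fall into $O(\log|V|)$ dyadic classes. By the triangle inequality, there is a class $B\subset X+H$ such that
\[
v(x)=\sum_{a\in B}\widehat u(a)\chi(a\cdot x)\qquad\text{satisfies}\qquad\|v1_S\|_2\gtrsim1.
\]
Since $\|v\|_2\le1$, all coefficients of $v$ have modulus at most $2|B|^{-1/2}$. By Cauchy--Schwarz, \eqref{eq:energyB} and~\eqref{eq:small},
\[
1\lesssim\|v1_S\|_2^4\le\frac{|S|}{|V|}\|v\|_4^4\lesssim\frac1{q^2}\cdot\frac{\En(B)}{|B|^2}\lesssim\frac{q^2}{|B|}.
\]
Therefore $|B|\lesssim q^2$ and $\|v\|_\infty\le2|B|^{1/2}\lesssim q$.

Finally, let $F=v1_S$. Since $\E F\overline v=\|v1_S\|_2^2\gtrsim1$, we have $\sum_{a\in B}|\widehat F(a)|^2\gtrsim1$. It follows that
\[
\frac1{q^2}\lesssim\frac1{|B|}\Big(\sum_{a\in B}|\widehat F(a)|^2\Big)^2\le\sum_a|\widehat F(a)|^4\le\|v\|_\infty^4\frac{\En(S)}{|V|^3}\lesssim\frac{q^4\,\En(S)}{|V|^3}.
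\]
So $\En(S)\gtrsim q^{3(d-1)}$. We have $|S|\lesssim q^{d-1}$ by~\eqref{eq:small}, and $\En(S)\le|S|^3$ always holds. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If the theorem fails for some $d$ and $\delta$, there is a sequence of caps with $q\to\infty$ and $|A|\approx q^{d-1}$, none of which has a set $S$ as required. Propositions~\ref{prop:cluster} and~\ref{prop:energy} and Lemma~\ref{lem:bsg} give, along a subsequence, sets $S'\subset\At$ with $|S'|\approx q^{d-1}$ and $|S'+S'|\lesssim|S'|$. This is a contradiction.
\end{proof}

\section{Extremal and counting results in fixed characteristic}\label{sec:fixed}

In this section $q$ is a power of a fixed prime $p$.

\subsection{The polynomial method inside a subgroup}

In dimension six, the argument of Ellenberg and Gijswijt~\cite{EG} does not improve on~\eqref{eq:trivial} when applied to the whole space. We apply it inside an additive subgroup, which need not be an $\F_q$-subspace.

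\begin{lemma}\label{lem:poly}
Let $U$ be an additive subgroup of $V$, and let $\lambda\in\F_q\setminus\{0,1\}$ satisfy $|U+\lambda U|\le|U|^{1.45}$. Suppose $S$ lies in a coset of $U$, and every solution of $z-x=\lambda(y-x)$ in $S$ has $x=y=z$. Then $|S|\le3|U|^{1-c}$, where $c=1/(1800\ln p)$.
\end{lemma}
\begin{proof}
The equation is translation invariant, so we may assume $S\subset U$. Choose $\F_p$-linear identifications $U\cong\F_p^k$ and $U+\lambda U\cong\F_p^\ell$, where $\ell\le1.45k$. The coordinates $L_1,\dots,L_\ell$ of $z-x-\lambda(y-x)$ are linear forms in $(x,y,z)\in\F_p^{3k}$. On $S^3$, the polynomial $\prod_{j=1}^{\ell}(1-L_j^{p-1})$ is the indicator of the diagonal.

Reduce this polynomial so that each variable has degree at most $p-1$. Every monomial has degree at most
\[
\frac{(p-1)\ell}{3}\le\Big(\frac12-\frac1{60}\Big)(p-1)k
\]
in one of $x$, $y$, $z$. By Hoeffding's inequality, at most $p^ke^{-k/1800}=|U|^{1-c}$ reduced monomials in $k$ variables have such a low degree. Grouping the terms by these monomials and applying Lemma~\ref{lem:slice} gives the bound.
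\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:count}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Averaging over the six-dimensional subspaces of $\PG(d,q)$ gives $m_2(d,q)\le2q^{d-6}m_2(6,q)$. So it suffices to treat $d=6$. Suppose for a contradiction that there is a sequence of caps $A\subset\PG(6,q)$ with $|A|\approx q^5$.

By Theorem~\ref{thm:structure} and Lemma~\ref{lem:pfr}, there are a subgroup $U\subset V=\F_q^7$ and a set $S\subset\At$ lying in one coset of $U$ such that
\[
|S|\approx|U|\gtrsim q^5.
\]
If no two vectors of a set $S'\subset\At$ are proportional, then for every $\lambda\notin\{0,1\}$ the equation $z-x=\lambda(y-x)$ has only diagonal solutions in $S'$. Indeed, any other solution would represent three distinct collinear points of $A$. We distinguish two cases.

Suppose at least half of the vectors in $S$ are proportional to no other vector of $S$. Let $S'$ consist of these vectors, and take any $\lambda\notin\{0,1\}$. Then $|U+\lambda U|\le q^7\lesssim|U|^{1.4}$. For large $q$, Lemma~\ref{lem:poly} gives $|S'|\le3|U|^{1-c}$, which contradicts $|S'|\approx|U|$.

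Otherwise there is $\lambda\notin\{0,1\}$ such that at least $|S|/(2q)$ vectors $x\in S$ have $\lambda x\in S$. Their differences lie in $U\cap\lambda^{-1}U$, so this subgroup has index $\lesssim q$ in $U$. Choose a coordinate $i$ that is nonzero on at least $|S|/7$ vectors of $S$, and let $U'=\{x\in U:x_i=0\}$. Then $|U'|\ge|U|/q\gtrsim q^4$. The subgroup $U'\cap\lambda^{-1}U'=U'\cap\lambda^{-1}U$ has index $\lesssim q$ in $U'$, and so
\[
|U'+\lambda U'|\lesssim q|U'|\lesssim|U'|^{1.25}.
\]
By averaging, some coset of $U'$ on which $x_i\neq0$ contains a set $S'\subset S$ with $|S'|\approx|U'|$. The coordinate $x_i$ is a nonzero constant on $S'$, so no two vectors of $S'$ are proportional. Lemma~\ref{lem:poly} gives $|S'|\le3|U'|^{1-c}$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
The space $\PG(d,q)$ has fewer than $2q^d$ points. Hence it has at most $(2q^d)^{m_2(d,q)}$ subsets of size at most $m_2(d,q)$. Apply Theorem~\ref{thm:main} and halve $\varepsilon$.
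\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

\begin{itemize}
\item The assumption $d\ge6$ enters through $|V|\ge q^7$, in~\eqref{eq:six} and in Lemma~\ref{lem:closure}. For $d=4$ and $d=5$, the point $x=0$ dominates the sixth moment in~\eqref{eq:six}, and our argument gives nothing.

\item Only Section~\ref{sec:fixed} uses that the characteristic is fixed. Over prime fields, Behrend's construction~\cite{Behrend} gives large sets with doubling constant $q^{o(1)}$ and no three-term progression. A proof in that case will have to use many ratios $\lambda$ at once. By Theorem~\ref{thm:structure}, a negative answer to the following question would extend Theorem~\ref{thm:main} to all prime fields with an absolute $\varepsilon$.

\begin{problem}
Is there a sequence of primes $q$ and caps $A\subset\PG(6,q)$ whose cones contain sets $S$ with $|S|\ge q^{5-o(1)}$ and $|S+S|\le q^{o(1)}|S|$?
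\end{problem}

\item Our proof uses a limiting argument and gives no numerical value of $\varepsilon(p)$. We do not know whether the exponent $\lfloor2d/3\rfloor$ of the known constructions is the correct one for any $d\ge4$.
\end{itemize}

\end{document}
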